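\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\UU}{\mathbb U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}

\title{Small-time controllability of Schr\"odinger equations\\ with a single control}
\author{Claude}
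\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bilinear Schr\"odinger equations with discrete spectrum and one scalar control are generically approximately controllable in large time. In small time, the known examples use several controls, acting through specially designed potentials.

We prove that one control also suffices in small time, and that this is the generic situation. On any connected Riemannian manifold and for any locally square integrable drift potential, it holds for a residual set of bounded control potentials. On a closed manifold, with a drift potential that is locally bounded on a dense open set, it holds for an open and dense set of smooth control potentials, described by explicit conditions at their critical points. In each case, every unitary operator is approximately reachable. For smooth potentials, the proof compresses the state into the wells of the control potential, where the cubic Taylor term can be used arbitrarily fast.
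\end{abstract}

\section{Introduction}

\subsection{The model}

Let $M$ be a smooth connected Riemannian manifold of dimension $d\geq1$, without boundary. It need not be complete, so domains of $\R^d$ are allowed. We study the equation
\begin{equation}\label{eq:main}
\begin{cases}
i\partial_t\psi(t,x)=\big(-\Delta+V(x)+u(t)W(x)\big)\psi(t,x), & (t,x)\in(0,T)\times M,\\
\psi(0,\cdot)=\psi_0,
\end{cases}
\end{equation}
where $V\in L^2_{\rm loc}(M,\R)$, $W\in L^\infty_{\rm loc}(M,\R)$, and the control $u:[0,T]\to\R$ is \textbf{scalar} and piecewise constant.

For each $u\in\R$, we fix a self-adjoint extension $H_u$ of $(-\Delta+V+uW)|_{C_c^\infty(M)}$ that commutes with complex conjugation. Our results hold for any such choice, for instance for Dirichlet conditions on a domain. The extension is unique when $M=\R^d$, $|W|\leq c(1+|x|^2)$ and
\begin{equation}\label{eq:V1}
V\in L^2_{\rm loc}(\R^d,\R),\qquad V(x)\geq -c(1+|x|^2),
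\end{equation}
see \cite[Corollary, p.~199]{RS2}. The solution $\psi(T;u,\psi_0)$ is the image of $\psi_0$ by a product $e^{-i\tau_nH_{u_n}}\cdots e^{-i\tau_1H_{u_1}}$ with $\tau_j\geq0$, which we call a \emph{propagator of duration} $T=\tau_1+\dots+\tau_n$. Norms without subscript are $L^2$-norms.

\begin{definition}[Small-time operator controllability]
System \eqref{eq:main} is \textbf{small-time approximately operator controllable} if, for every unitary operator $L$ on $L^2(M,\C)$, all $\psi_1,\dots,\psi_N\in L^2(M,\C)$ and every $\eps>0$, there exist $T\in[0,\eps]$ and a piecewise constant $u:[0,T]\to\R$ such that
$$\|\psi(T;u,\psi_\nu)-L\psi_\nu\|<\eps,\qquad \nu=1,\dots,N.$$
\end{definition}

The case $N=1$ is the usual small-time $L^2$-approximate controllability on the unit sphere, global phase included.

\subsection{Results}

\subsubsection{One generic control is enough}

Beauchard and Pozzoli \cite[Theorem 2]{BP24} considered the two-input system
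\begin{equation}\label{eq:BP}
i\partial_t\psi=\big(-\Delta+V(x)+u_1(t)|x|^2+u_2(t)W_2(x)\big)\psi,\qquad x\in\R^d,
\end{equation}
where $V$ satisfies \eqref{eq:V1} and
\begin{equation}\label{eq:V2}
|V(x)|\leq c|x|^\gamma\ \text{ near }0,\qquad\text{for some }\gamma>\max\{-2,-d/2\}.
\end{equation}
They proved its small-time $L^2$-approximate controllability for $W_2$ in a dense subset of $L^\infty(\R^d,\R)$. Their proof rests on the quadratic control. We show that this control can be removed, and that $\R^d$ can be replaced with any manifold.

Below, $C^k_b(\R^d,\R)$ is the space of $C^k$ functions that are bounded together with their derivatives of order at most $k$. A set is \emph{residual} if it contains a countable intersection of dense open sets.

\begin{theorem}\label{thm:generic}
Let $V\in L^2_{\rm loc}(M,\R)$.
\begin{enumerate}
\item System \eqref{eq:main} is small-time approximately operator controllable for every $W$ in a residual subset of $L^\infty(M,\R)$.
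\item Assume that $V$ is locally bounded on a dense open subset of $M$, and let $3\leq k\leq\infty$. If $M$ is compact, the same property holds for every $W$ in an \textbf{open and dense} subset of $C^k(M,\R)$. If $M=\R^d$, it holds for every $W$ in a residual subset of $C_b^k(\R^d,\R)$.
\end{enumerate}
\end{theorem}

In particular, the theorem of \cite{BP24} remains true with $u_1\equiv0$, without assumption \eqref{eq:V2}, and for the simultaneous control of any finite number of states. Both statements allow Coulomb singularities in $\R^3$ and drifts with continuous spectrum.

\subsubsection{An explicit sufficient condition}

Statement 2 is the harder one, and it follows from a criterion that can be checked on a given potential. Let $W\in C^3(M,\R)$. A \emph{well} of $W$ is a critical point $a$ at which the Hessian is positive definite. Its \emph{basin} $\Omega_a$ is the open set of points whose trajectory for $\dot x=-\nabla W(x)$ converges to $a$. In normal coordinates centred at $a$ that diagonalize the Hessian,
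\begin{equation}\label{eq:taylor}
W(x)=W(a)+Q_a(x)+C_a(x)+o(|x|^3),\qquad Q_a(x)=\frac12\sum_{j=1}^d\mu_{a,j}x_j^2,
\end{equation}
where $\mu_{a,j}>0$ and $C_a$ is a cubic form.

\begin{theorem}\label{thm:explicit}
Let $V\in L^2_{\rm loc}(M,\R)$ and $W\in C^3(M,\R)$. Assume that $V$ is bounded near each well of $W$, and that:
\begin{itemize}
\item[\rm(H1)] almost every point of $M$ belongs to the basin of a well;
\item[\rm(H2)] the numbers $\mu_{a,j}$, where $a$ is a well and $1\leq j\leq d$, are pairwise distinct;
\item[\rm(H3)] for each well $a$, the only change of signs $x\mapsto(\pm x_1,\dots,\pm x_d)$ that preserves $C_a$ is the identity;
\item[\rm(H4)] for each well $a$, there is no splitting $x=(x',x'')$ of the coordinates into two nonempty groups such that $C_a(x)=C'(x')+C''(x'')$.
\end{itemize}
Then system \eqref{eq:main} is small-time approximately operator controllable.
\end{theorem}

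Every Morse function on a closed manifold satisfies (H1). Assumptions (H3) and (H4) hold when no coefficient of $C_a$ vanishes. For $d=1$ they reduce to $W'''(a)\neq0$.

\begin{remark}
Theorem \ref{thm:explicit} applies in the following cases.
\begin{enumerate}
\item $M=\R/2\pi\Z$, $V$ is bounded and $W=\cos x+\frac14\sin2x$. The two critical points are nondegenerate and solve $\sin x=(\sqrt3-1)/2$. At these points $W'''=-3\sin x\neq0$.
\item $M=\R^d$, $V$ is bounded near $0$, and $W$ is the analytic Schwartz function $-e^{-F}$, where
$$F(x)=\sum_{j=1}^d jx_j^2+\frac{\sin s-s}{d},\qquad s=x_1+\dots+x_d .$$
Indeed $F$ is uniformly convex and minimal at $0$, with $\mu_{0,j}=2j$ and $C_0=-s^3/(6d)$.
\item $M=\R^d$, $V$ satisfies \eqref{eq:V1} and \eqref{eq:V2}, and $W=\kappa|x|^2+W_2$ with $\kappa$ large. Here $W_2\in C^3_b$, $\nabla W_2(0)\neq0$, $\Hess W_2(0)$ has simple eigenvalues, and the cubic term of $W_2$ at $0$, written in an eigenbasis, satisfies (H3) and (H4). Indeed $W$ is uniformly convex, and its only well is nonzero and tends to $0$ as $\kappa\to\infty$. Thus \eqref{eq:BP} is controllable for an explicit open and dense set of $W_2\in C_b^3$, even under the constraint $u_1=\kappa u_2$.
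\end{enumerate}
\end{remark}

\subsubsection{Limiting examples}

None of (H1)--(H4) can be dropped, even for $V=0$.
\begin{itemize}
\item If $W$ is constant on a nonempty open set $O$, which (H2)--(H4) allow, then by \eqref{eq:duhamel} below every solution starting from $\psi_0\in C_c^\infty(O)$ stays within distance $T\|H_0\psi_0\|$ of $\C\psi_0$. This is an instance of the obstruction in \cite{BBS}.
\item On $\R$, the potentials $\arctan((x^2-1)^2)$ and $x^2$ violate only (H2) and only (H3), respectively. In both cases even states remain even.
\item On $\R^2$, the potential $\sum_{j=1}^2(jx_j^2+\sin x_j-x_j)$ violates only (H4), and product states remain products.
\end{itemize}
A function on a closed manifold can be made constant near a maximum by a $C^1$-small perturbation. Hence the openness in Theorem \ref{thm:generic} fails in $C^1$. We do not decide whether it holds in $C^2$, and we do not claim that (H1)--(H4) are necessary.

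\subsection{The technique: compression into the wells and cubic loops}

A short and strong pulse multiplies the state by $e^{isW}$. For a generic $W\in L^\infty$, these operators approximate every multiplication by a phase, and we show that the control of phases implies operator controllability.

For smooth $W$ a different mechanism is needed. The saturation method of \cite{DN} produces $e^{-is|\nabla W|^2}$ for $s\geq0$ only, and there is no second potential with which to recover the other sign. We work instead at a scale $\lambda\ll1$ around the wells. In the variable $y=x/\lambda$, with time measured in units of $\lambda^2$ and $u=\lambda^{-4}v$, the Hamiltonian near $a$ is, up to an additive constant,
$$-\Delta_y+v(t)\big(Q_a(y)+\lambda C_a(y)\big)+o(\lambda).$$
Its quadratic part defines an exactly controllable system on a product of copies of $SL_2(\R)$. A closed loop of that system takes a time of order $\lambda^2$, and moves the state by an amount of order $\lambda$ because of the cubic term. Repeating the loop about $1/\lambda$ times gives a motion of order one in a time of order $\lambda$. These motions generate all unitary operators in each well.

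It remains to bring the state to this scale, with a profile \emph{independent of $\lambda$}. We first move the mass near the wells by gradient descent. We then let $u$ grow geometrically, with a bound on the energy given by a virial inequality, until the quadratic approximation is accurate enough to dilate the state. Time reversal provides the way back.

\subsection{Literature review}

\subsubsection{Large-time controllability}

Exact controllability in $L^2$ is impossible with bounded control potentials \cite{BMS}. For drifts with discrete spectrum, approximate controllability in large time with one control is generic \cite{MS,Ner10}, and spectral conditions also give simultaneous controllability \cite{BCCS}. Theorem \ref{thm:generic} is a small-time counterpart of these results, with no assumption on the spectrum.

\subsubsection{Small-time controllability}

Obstructions in small time were found in \cite{BCT,BBS}. Duca and Nersesyan \cite{DN} obtained the small-time control of phases on $\T^d$. The first global result is \cite{BP24}, from which we borrow the language of reachable operators and the principle that contracting space speeds up the dynamics. In \cite{BP25}, global controllability is deduced from the control of phases, with $2d$ controls on $\T^d$ and $d+1$ controls on $\R^d$. There are extensions to magnetic drifts \cite{Poz} and to nonlinear equations \cite{BCP,Ner26}, the latter in Sobolev norms, which we do not consider.

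The closest results on manifolds are due to Parada \cite{Par}, for compact normal homogeneous spaces, and to Buffe, Duca and Parada \cite{BDP}, for all closed manifolds. They construct particular finite families of control potentials; on the sphere $S^d$, the one in \cite{Par} has $d+2$ elements. To our knowledge, no equation of the form \eqref{eq:main} with a single control was known to be small-time approximately controllable. Proposition \ref{prop:phases} below extends the passage from phases to states of \cite{BP25,Par} to operators and to arbitrary $M$ and $V$.

\subsubsection{Related ideas}

The representation of $SL_2(\R)$ is used to control harmonic oscillators in \cite{AKP}. That quadratic Hamiltonians and one nonlinear term should generate all unitaries is a principle of Lloyd and Braunstein \cite{LB}; see \cite{GPRR} for protocols that modulate an anharmonic trap. Concentrating a state at the minima of a potential by increasing its relative strength is the idea of the optimization algorithm in \cite{LHLW}.

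\subsection{Structure of the paper}

Section \ref{sec:prelim} gathers the tools. In Section \ref{sec:reduction}, we reduce the problem to a microscopic scale and prove Statement 1 of Theorem \ref{thm:generic}. Section \ref{sec:wells} treats the control inside the wells. Section \ref{sec:compression} treats the compression and ends the proof of Theorem \ref{thm:explicit}. Statement 2 of Theorem \ref{thm:generic} is proved in Section \ref{sec:generic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Two approximation principles}

Let $B_n,B$ be self-adjoint operators, and let $D$ be a core of $B$ contained in the domain of every $B_n$. Then
\begin{equation}\label{eq:core}
B_n\psi\to B\psi\ \text{ for all }\psi\in D\qquad\Longrightarrow\qquad e^{iB_n}\to e^{iB}\ \text{ strongly}.
\end{equation}
Indeed, $(B_n+i)^{-1}(B+i)\psi\to\psi$ for $\psi\in D$, so the resolvents converge strongly and \cite[Theorem VIII.21]{RS1} applies.

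If $H$ is self-adjoint and $\xi\in C^1([0,T],L^2)\cap C^0([0,T],D(H))$, Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\|e^{-iTH}\xi(0)-\xi(T)\|\leq\int_0^T\|(i\partial_t-H)\xi(t)\|\,dt .
\end{equation}
We apply this to compactly supported functions that are either $C^2$, or $H^2$ with $V$ bounded near their support. By mollification, they belong to $D(H_u)$, and $H_u$ acts on them as $-\Delta+V+uW$.

\subsection{Approximately reachable operators}

Let $\UU$ be the unitary group of $L^2(M,\C)$. It is a topological group for the strong topology. For $T\geq0$, let $\cR_T$ be the set of $L\in\UU$ that, for every $T'>T$, are strong limits of propagators of duration at most $T'$. These sets are closed in $\UU$, and
$$\cR_T\cR_{T'}\subset\cR_{T+T'},\qquad \cR_0=\bigcap_{T>0}\cR_T.$$
Small-time approximate operator controllability means that $\cR_0=\UU$.

\begin{lemma}\label{lem:basic}
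\begin{enumerate}
\item For every $s\in\R$, $e^{isW}\in\cR_0$.
\item If $U\in\cR_T$, then the operator $U^\top:\psi\mapsto\overline{U^{-1}\overline\psi}$ belongs to $\cR_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{1.} As $\tau\to0^+$, $-\tau H_{-s/\tau}$ converges to $sW$ on $C^\infty_c(M)$, which is a core of $sW$. We conclude by \eqref{eq:core}.

\emph{2.} The map $U\mapsto U^\top$ is continuous, reverses products and fixes each $e^{-i\tau H_u}$.
\end{proof}

\subsection{Bounded generators}

Let $\Gamma$ be a closed subsemigroup of the unitary group of a Hilbert space, containing the identity. The bounded self-adjoint operators $B$ such that $e^{itB}\in\Gamma$ for all $t\in\R$ form a real vector space stable under $i[\cdot,\cdot]$, by Lie's product and commutator formulas. We denote its complex span by $\fg(\Gamma)$. It is a Lie algebra, with the following properties.
\begin{itemize}
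\item If $B_n\in\fg(\Gamma)$, $B_n\to B$ and $B_n^*\to B^*$ strongly, then $B\in\fg(\Gamma)$. This follows from \eqref{eq:core}, applied to real and imaginary parts.
\item If $\fg(\Gamma)$ contains all bounded self-adjoint operators on a closed subspace $E$, extended by $0$ on $E^\perp$, then $\Gamma$ contains all unitaries of $E$, extended by the identity. Indeed, every unitary is of the form $e^{iB}$ with $B$ bounded and self-adjoint.
\end{itemize}

\subsection{A transport property}

For a diffeomorphism $\Phi$ between open subsets of $M$, we set $\Phi_*\psi=(|\det d\Phi|^{-1/2}\psi)\circ\Phi^{-1}$, so that $\|\Phi_*\psi\|=\|\psi\|$. The next lemma is the WKB approximation; versions of it are used for control purposes in \cite{BCP,Ner26}.

\begin{lemma}\label{lem:transport}
Let $\Omega\subset M$ be open and $S\in C^3(\Omega,\R)$. Assume that, for each $t\in[0,1]$, the formula $\Phi_t(x)=\exp_x(2t\nabla S(x))$ defines a diffeomorphism from $\Omega$ onto an open set. Then there exists a real continuous function $S_1$ on $\Phi_1(\Omega)$ such that, for every $\psi\in L^2(\Omega)$,
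$$\big\|e^{-i\tau H_0}e^{iS/\tau}\psi-e^{iS_1/\tau}(\Phi_1)_*\psi\big\|\underset{\tau\to0^+}{\longrightarrow}0.$$
\end{lemma}

\begin{proof}
By density we may take $\psi\in C_c^\infty(\Omega)$. The set $O=\{(t,\Phi_t(x))\,;\,t\in[0,1],x\in\Omega\}$ is open in $[0,1]\times M$. By the method of characteristics, the $C^2$ function defined on $O$ by $S_t\circ\Phi_t=S+t|\nabla S|^2$ satisfies
$$\partial_tS_t+|\nabla S_t|^2=0,\qquad \partial_t\Phi_t=2(\nabla S_t)\circ\Phi_t.$$
The function $b_t=(\Phi_t)_*\psi$ is $C^1$ with compact support in $O$, and by Liouville's formula
$$\mathcal Tb:=\partial_tb+2\nabla S_t\cdot\nabla b+(\Delta S_t)b=0.$$
For any $\tilde b\in C_c^\infty(O)$,
$$(i\partial_t-\tau H_0)\big(e^{iS_t/\tau}\tilde b_t\big)=e^{iS_t/\tau}\big(i\mathcal T\tilde b-\tau H_0\tilde b_t\big).$$
By \eqref{eq:duhamel}, the upper limit of the norm in the statement is at most
$$\|\tilde b_0-b_0\|+\|\tilde b_1-b_1\|+\int_0^1\|\mathcal T(\tilde b-b)\|\,dt.$$
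We let $\tilde b\to b$ in $C^1$, with supports in a fixed compact subset of $O$.
\end{proof}

\section{Reduction to a microscopic scale}\label{sec:reduction}

In this section, we isolate two properties that together give the control of unitaries: the state can be compressed around some points, and its profile can be controlled there. We then check both properties when all phases are reachable.

\subsection{Microscopic profiles}

Let $A\subset M$ be finite. We choose normal coordinates $x$ at each $a\in A$, and $r>0$ so small that the balls $B_a=B(a,r)$ have disjoint compact closures contained in the coordinate charts. Let $m(x)dx$ be the Riemannian volume on $B_a$. Let $\chi\in C_c^\infty(\{|x|<r\},[0,1])$ be equal to $1$ for $|x|\leq r/2$.

The space of profiles is
$$\cH_A=L^2(A\times\R^d,\C)=\bigoplus_{a\in A}\cH_a,\qquad\cH_a=L^2(\R^d,\C),$$
and $1_a$ is the projection onto $\cH_a$. For $\lambda\in(0,1]$ and $\phi=(\phi_a)\in\cH_A$, we set
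$$(J_\lambda\phi)(x)=\chi(x)\,m(x)^{-1/2}\lambda^{-d/2}\phi_a(x/\lambda)\quad\text{on }B_a,$$
and $J_\lambda\phi=0$ outside these balls. The operator $J_\lambda:\cH_A\to L^2(M)$ has norm at most $1$ and commutes with complex conjugation. Moreover $\langle J_\lambda\phi,J_\lambda\phi'\rangle\to\langle\phi,\phi'\rangle$ as $\lambda\to0$.

We denote by $\mathcal S_A$ the Schwartz space on $A\times\R^d$. Its topology is given by the norms
$$\|\phi\|_{(k)}=\sum_{|\alpha|+|\beta|\leq k}\|y^\alpha\partial^\beta\phi\|.$$

\begin{lemma}\label{lem:free}
Assume that $\sup_{0<\rho<r}\rho^{-d}\int_{B(a,\rho)}V^2<\infty$ for every $a\in A$, and let $\tau\geq0$. Then
$$\|e^{-i\lambda^2\tau H_0}J_\lambda\phi-J_\lambda e^{i\tau\Delta}\phi\|=O(\lambda^2),$$
uniformly for $\phi$ in bounded subsets of $\mathcal S_A$. If $V$ is bounded on the balls $B_a$, the left-hand side is also at most $c\lambda\|\phi\|_{(3)}$, with $c$ independent of $\lambda$ and $\phi$.
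\end{lemma}

\begin{proof}
Up to a smooth potential, $m^{1/2}\Delta m^{-1/2}=\sum\partial_j\mathrm g^{jk}\partial_k$, where $\mathrm g^{jk}=\delta^{jk}+O(|x|^2)$ is the inverse metric. Hence
$$\|\lambda^2\Delta J_\lambda\phi-J_\lambda\Delta\phi\|=\Big\|\sum_{j,k}b_{jk}(\lambda y)\partial_j\partial_k\phi+\lambda\sum_jb_j(\lambda y)\partial_j\phi+\lambda^2b(\lambda y)\phi\Big\|,$$
where the coefficients are smooth and compactly supported, $b_{jk}=O(|x|^2)$ and $b_j=O(|x|)$. This quantity is bounded both by $c\lambda^2\|\phi\|_{(4)}$ and by $c\lambda\|\phi\|_{(3)}$.

Splitting $B_a$ into $\{|x|\leq\lambda\}$ and dyadic shells gives $\|VJ_\lambda\phi\|\leq c\sup_y(1+|y|)^d|\phi(y)|$. If $V$ is bounded on the balls, then $\|VJ_\lambda\phi\|\leq c\|\phi\|$. Finally, $e^{it\Delta}$ is bounded for each norm $\|\cdot\|_{(k)}$, uniformly in $t\in[0,\tau]$. We apply \eqref{eq:duhamel} with $H=\lambda^2H_0$ and $\xi(t)=J_\lambda e^{it\Delta}\phi$.
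\end{proof}

\begin{definition}[Microscopically reachable operators]
We denote by $\cG_A$ the set of unitaries $L$ of $\cH_A$ with the following property: given $\phi_1,\dots,\phi_N\in\cH_A$ and $\eps>0$, for every small enough $\lambda$ there exists $U\in\cR_\eps$ such that $\|UJ_\lambda\phi_\nu-J_\lambda L\phi_\nu\|\leq\eps$ for all $\nu$.
\end{definition}

Since $\|J_\lambda\|\leq1$, it is enough to test this property on $\mathcal S_A$. By the triangle inequality, $\cG_A$ is a closed subsemigroup of the unitary group of $\cH_A$.

\subsection{Proof strategy: compression, control and time reversal}

\begin{proposition}\label{prop:strategy}
Let $\mathcal A\subset M$ be at most countable, and let $(\Omega_a)_{a\in\mathcal A}$ be disjoint open sets that cover $M$ up to a null set. Assume that every finite $A\subset\mathcal A$ has the following two properties.
\begin{itemize}
\item[\rm(C)] Given $\eps>0$ and finitely many $\psi_\nu\in C_c^\infty(\Omega_{a_\nu})$ with $a_\nu\in A$, there exist $\phi_\nu\in\cH_{a_\nu}$, a sequence $\lambda_n\to0$ and operators $U_n\in\cR_\eps$ such that $\|U_n\psi_\nu-J_{\lambda_n}\phi_\nu\|\leq\eps$ for all $\nu$ and $n$.
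\item[\rm(M)] $\cG_A$ contains $e^{i\Delta/2}$, and $e^{i\varphi}$ for every continuous $\varphi:A\times\R^d\to\R$.
\end{itemize}
Then $\cR_0$ contains every unitary operator that maps each $L^2(\Omega_a)$ onto itself.
\end{proposition}

\begin{proof}
\emph{Step 1: We prove that $\cG_A$ contains every unitary that maps each $\cH_a$ onto itself.}
By the formula for the kernel of $e^{it\Delta}$, the operator $e^{-i|y|^2/2}e^{i\Delta/2}e^{-i|y|^2/2}$ is the unitary Fourier transform $\mathcal F$, up to a constant phase. Thus $\mathcal F$ and $\mathcal F^{-1}=\mathcal F^3$ belong to $\cG_A$.

Fix $a\in A$. For $\xi,\eta\in\R^d$, the Lie algebra $\fg(\cG_A)$ contains $1_ae^{i\xi\cdot y}$ by (M), and the translation $1_ae^{\eta\cdot\nabla}$ by conjugation with $\mathcal F$. Their commutator is
$$(1-e^{i\xi\cdot\eta})\,1_ae^{i\xi\cdot y}e^{\eta\cdot\nabla}.$$
So $1_ae^{i\xi\cdot y}e^{\eta\cdot\nabla}\in\fg(\cG_A)$ when $\xi\cdot\eta\notin2\pi\Z$, and then for all $\xi,\eta$ by strong continuity. These operators span a unital $*$-algebra acting irreducibly on $\cH_a$. By the density theorems of von Neumann and Kaplansky, every bounded self-adjoint operator on $\cH_a$ is the strong limit of a sequence of self-adjoint elements of this algebra. It therefore belongs to $\fg(\cG_A)$, which gives Step 1.

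\medskip
\noindent\emph{Step 2: Conclusion.}
Let $L\in\UU$ map each $L^2(\Omega_a)$ onto itself. It suffices to approximate $L$ on a finite orthonormal family $\psi_\nu\in L^2(\Omega_{a_\nu})$, $1\leq\nu\leq N$. Set $\psi'_\nu=\overline{L\psi_\nu}\in L^2(\Omega_{a_\nu})$.

By density, (C) extends to $L^2$ functions. Applying it to these $2N$ functions, with $\eps$ small, gives $\phi_\nu,\phi'_\nu\in\cH_{a_\nu}$ such that
$$U_n\psi_\nu=J_{\lambda_n}\phi_\nu+O(\eps),\qquad U_n\psi'_\nu=J_{\lambda_n}\phi'_\nu+O(\eps).$$
Here and below, the implicit constants depend only on $N$. Letting $n\to\infty$, we see that the Gram matrices of $(\phi_\nu)$ and of $(\phi'_\nu)$ are $\mathrm{Id}+O(\eps)$. After applying the Gram--Schmidt process in each $\cH_a$, we may assume that both families are orthonormal.

By Step 1, some element of $\cG_A$ maps $\phi_\nu$ to $\overline{\phi'_\nu}$ for all $\nu$. For $n$ large, there is thus $U'\in\cR_\eps$ such that
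$$U'U_n\psi_\nu=\overline{J_{\lambda_n}\phi'_\nu}+O(\eps)=\overline{U_n\psi'_\nu}+O(\eps).$$
Hence $U_n^\top U'U_n\psi_\nu=L\psi_\nu+O(\eps)$, and $U_n^\top U'U_n\in\cR_{3\eps}$ by Lemma \ref{lem:basic}.
\end{proof}

\subsection{From phases to unitary operators}

\begin{proposition}\label{prop:phases}
If $e^{i\varphi}\in\cR_0$ for every measurable $\varphi:M\to\R$, then $\cR_0=\UU$.
\end{proposition}

\begin{proof}
Call a ball $B(a,\rho)$ \emph{admissible} if $a$ is a Lebesgue point of $V^2$ and $2\rho$ is smaller than the injectivity radius at $a$. Admissible balls cover $M$.

\medskip
\noindent\emph{Step 1: We prove that $\fg(\cR_0)$ contains all bounded operators on $L^2(B)$, for every admissible ball $B$.}
By Vitali's covering theorem, $B$ belongs to a countable family of disjoint admissible balls $\Omega_a$, indexed by their centres, that covers $M$ up to a null set. It is enough to check the assumptions of Proposition \ref{prop:strategy} for this family. Let $A$ be a finite set of centres.

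Lemma \ref{lem:free} gives $e^{i\Delta/2}\in\cG_A$. Moreover $J_\lambda e^{i\varphi}=e^{i\varphi_\lambda}J_\lambda$, where $\varphi_\lambda(x)=\varphi(a,x/\lambda)$ on $B_a$ and $\varphi_\lambda=0$ elsewhere. This proves (M).

For (C), we use Lemma \ref{lem:transport} on $\bigcup_{a\in A}\Omega_a$, with $S=-(1-\lambda)|x|^2/4$ in normal coordinates. Then $\Phi_t(x)=(1-t+t\lambda)x$. For $\psi\in C_c^\infty(\Omega_a)$ and $\lambda$ small, $(\Phi_1)_*\psi=J_\lambda\phi$, where $\phi=m^{1/2}\psi\in\cH_a$ does not depend on $\lambda$. Extend $S$ and $S_1$ by $0$. The operator $e^{-iS_1/\tau}e^{-i\tau H_0}e^{iS/\tau}$ belongs to $\cR_\tau$, and the image of $\psi$ by this operator tends to $J_\lambda\phi$ as $\tau\to0$. This proves (C).

\medskip
\noindent\emph{Step 2: Conclusion.}
Let $f\otimes h$ denote the operator $\psi\mapsto(\int\overline h\psi)f$. Call an open set $E$ \emph{good} if $f\otimes h\in\fg(\cR_0)$ for all $f,h\in L^2(E)$. Let $E_1,E_2$ be good sets that intersect, and let $e$ be a unit vector of $L^2(E_1\cap E_2)$. For $f\in L^2(E_1)$ and $h\in L^2(E_2)$,
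$$f\otimes h=[f\otimes e,\,e\otimes h]+\Big(\int\overline hf\Big)e\otimes e\ \in\fg(\cR_0).$$
Thus $E_1\cup E_2$ is good. Since $M$ is connected, every compact set lies in a connected finite union of admissible balls, which is good by Step 1. Passing to the limit, $\fg(\cR_0)$ contains all finite rank operators, and then all bounded operators.
\end{proof}

\subsection{Generic bounded potentials}

The following Baire argument is of the type used by Kaufman \cite{Kau} to construct Kronecker sets.

\begin{proof}[Proof of Theorem \ref{thm:generic}, Statement 1]
Let $\sigma$ be a probability measure on $M$ equivalent to the volume. For operators of multiplication by unimodular functions, strong convergence is the same as convergence of the functions in $L^2(\sigma)$. Let $(e^{i\varphi_l})_{l\in\N}$ be dense among unimodular functions, and set
$$O_{l,n}=\big\{W\in L^\infty(M,\R)\,;\ \exists s\in\R,\ \|e^{isW}-e^{i\varphi_l}\|_{L^2(\sigma)}<1/n\big\}.$$
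This set is open. It is also dense: given $W_0\in L^\infty(M,\R)$ and $s>0$, let $\theta:M\to[0,2\pi)$ be congruent to $\varphi_l-sW_0$ modulo $2\pi$. Then $W=W_0+\theta/s$ satisfies $e^{isW}=e^{i\varphi_l}$ and $\|W-W_0\|_{L^\infty}\leq2\pi/s$.

If $W\in\bigcap_{l,n}O_{l,n}$, then $\cR_0$ contains all phases, by Lemma \ref{lem:basic} and because $\cR_0$ is closed. Proposition \ref{prop:phases} gives the conclusion.
\end{proof}

\section{Control inside the wells}\label{sec:wells}

In this section and the next one, $V$ and $W$ satisfy the assumptions of Theorem \ref{thm:explicit}, and $A$ is a finite set of wells. We use the coordinates of \eqref{eq:taylor}, and take $r$ so small that $V$ is bounded on the balls $B_a$. Our goal here is the following result.

\begin{proposition}\label{prop:M}
Property {\rm(M)} holds.
\end{proposition}

\subsection{Expansion of the dynamics}

A \emph{symbol} is a family $f=(f_a)_{a\in A}$ of real polynomials in $(y,p)\in\R^{2d}$, for instance $Q=(Q_a)$ or $C=(C_a)$. Its Weyl quantization $f^w$, in which $p$ becomes $-i\nabla$, acts on $\mathcal S_A$ componentwise. The group
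$$G=SL_2(\R)^{A\times\{1,\dots,d\}}$$
acts on $A\times\R^{2d}$, the factor $(a,j)$ acting linearly on the variables $(y_j,p_j)$ of the copy $a$. We identify its Lie algebra with the space $\mathfrak q$ of symbols whose components are sums over $j$ of quadratic forms in $(y_j,p_j)$.

We use standard facts on the metaplectic representation \cite[Chapter 4]{Fol}. Let $h$ be a real quadratic form on $\R^{2d}$, and $g$ its Hamiltonian flow at time $1$. Then $e^{-ih^w}$ is bounded for each norm $\|\cdot\|_{(k)}$, and $e^{ih^w}f^we^{-ih^w}=(f\circ g)^w$. Moreover, a product of such operators is determined up to a sign by the product of the corresponding matrices $g$.

A \emph{letter} is a pair $\omega=(s,\tau)\in\R\times[0,\infty)$. We associate with it the symbol $h_s=|p+s\nabla Q(y)|^2\in\mathfrak q$, the flow $g_\omega\in G$ of $h_s$ at time $\tau$, and
\begin{gather*}
\cU^\lambda_\omega=e^{-is\lambda^{-2}W}e^{-i\lambda^2\tau H_0}e^{is\lambda^{-2}W},\qquad
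U_\omega=e^{-isQ}e^{i\tau\Delta}e^{isQ}=e^{-i\tau h_s^w},\\
P_\omega=s\,(C\circ g_\omega-C).
\end{gather*}
A \emph{word} is a finite sequence of letters. We extend $\cU^\lambda_\omega$, $U_\omega$ and $g_\omega$ to words by multiplication, and $P_\omega$ by the rule
\begin{equation}\label{eq:cocycle}
P_{\omega\omega'}=P_\omega\circ g_{\omega'}+P_{\omega'}.
\end{equation}
Thus $P_\omega$ belongs to the finite-dimensional space $\cP$ of homogeneous cubic symbols. If $|\omega|$ is the sum of the numbers $\tau$ in the word $\omega$, then $\cU^\lambda_\omega\in\cR_{\lambda^2|\omega|}$.

\begin{lemma}\label{lem:expansion}
For every word $\omega$, there exists $c>0$ such that, for all $\lambda\in(0,1]$ and $\phi\in\mathcal S_A$,
\begin{equation}\label{eq:order0}
\|\cU_\omega^\lambda J_\lambda\phi-J_\lambda U_\omega\phi\|\leq c\lambda\|\phi\|_{(3)}.
\end{equation}
Moreover, as $\lambda\to0$ and uniformly for $\phi$ in bounded subsets of $\mathcal S_A$,
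\begin{equation}\label{eq:order1}
\|\cU_\omega^\lambda J_\lambda\phi-J_\lambda U_\omega(1-i\lambda P_\omega^w)\phi\|=o(\lambda).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z$ be the operator that multiplies $\cH_a$ by the constant $e^{is\lambda^{-2}W(a)}$. By \eqref{eq:taylor}, for $|\lambda y|<r$,
$$\lambda^{-2}\big(W(\lambda y)-W(a)\big)=Q_a(y)+\lambda C_a(y)+\lambda|y|^3\varpi(\lambda y),$$
where $\varpi$ is bounded and tends to $0$ at $0$. Therefore
\begin{align*}
e^{is\lambda^{-2}W}J_\lambda\phi&=J_\lambda Ze^{isQ}\phi+O(\lambda\|\phi\|_{(3)}),\\
e^{is\lambda^{-2}W}J_\lambda\phi&=J_\lambda Ze^{isQ}(1+is\lambda C)\phi+o(\lambda),
\end{align*}
the second estimate being uniform on bounded subsets of $\mathcal S_A$.

For a letter, we combine these estimates for $s$ and $-s$ with Lemma \ref{lem:free}. The operator $Z$ preserves the norms $\|\cdot\|_{(k)}$ and commutes with the other operators on $\cH_A$, so $Z$ and $Z^{-1}$ cancel. This gives \eqref{eq:order0}. It also gives \eqref{eq:order1}, because
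$$(1-is\lambda C)U_\omega(1+is\lambda C)\phi=U_\omega\big(1-is\lambda(U_\omega^{-1}CU_\omega-C)\big)\phi+O(\lambda^2).$$
The case of a word follows by induction, using \eqref{eq:cocycle} and $U_{\omega'}^{-1}P_\omega^wU_{\omega'}=(P_\omega\circ g_{\omega'})^w$.
\end{proof}

\subsection{Exact control of the quadratic part}

The next proof uses the classical recurrence argument of \cite{JS}.

\begin{lemma}\label{lem:quadratic}
Every $g\in G$ is equal to $g_\omega$ for some word $\omega$. For every $h\in\mathfrak q$, there exists a word $\omega$ such that $U_\omega=e^{-ih^w}$. In particular, $e^{-ih^w}\in\cG_A$.
\end{lemma}

\begin{proof}
The symbols $h_s$, $s\neq0$, span the same space as $|p|^2$, $p\cdot\nabla Q$ and $|\nabla Q|^2$. Iterated Poisson brackets with $p\cdot\nabla Q$ produce, up to nonzero factors,
$$\sum_{a,j}\mu_{a,j}^n\,1_ap_j^2\qquad\text{and}\qquad\sum_{a,j}\mu_{a,j}^{n+2}\,1_ay_j^2,\qquad n\in\N.$$
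By (H2) and Vandermonde's formula, the Lie algebra generated by the $h_s$ contains each $1_ap_j^2$ and $1_ay_j^2$. It is therefore equal to $\mathfrak q$. The attainable sets of a bracket-generating family have nonempty interior \cite[Theorem 8.1]{AS}, so the semigroup $\Gamma=\{g_\omega\}$ contains a nonempty open subset $O$ of $G$.

The set $\mathfrak w$ of those $h\in\mathfrak q$ whose flow for positive times lies in $\overline\Gamma$ is a convex cone, by Lie's product formula. For $s\neq0$, it contains $h_s+h_{-s}=2|p|^2+2s^2|\nabla Q|^2$, which is positive definite. The flow of this symbol is relatively compact, so its values at positive times approximate those at negative times. Hence
$$-h_s=h_{-s}-(h_s+h_{-s})\in\mathfrak w.$$
Since $G$ is connected and the $h_s$ generate $\mathfrak q$, we get $\overline\Gamma=G$. For every $g\in G$, the open set $O^{-1}g$ then meets $\Gamma$, so $g\in O\Gamma\subset\Gamma$.

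Given $h\in\mathfrak q$, choose $\omega'$ such that $g_{\omega'}$ is the flow of $h$ at time $1/2$. Then $U_{\omega'}=\pm e^{-ih^w/2}$ on each $\cH_a$, and we take $\omega=\omega'\omega'$. The last claim follows from \eqref{eq:order0}.
\end{proof}

\subsection{Cubic loops}

A \emph{loop} is a word $\omega$ with $g_\omega=\mathrm{Id}$. Let $\cK$ be the closure in $\cP$ of
$$\{P_\omega/n\,;\ \omega\text{ is a loop},\ n\in\N^*\}.$$

\begin{lemma}\label{lem:cubic}
If the monomial $y^\alpha$ appears in $C_a$, then $e^{-it1_ay^\alpha}\in\cG_A$ for every $t\in\R$.
\end{lemma}

\begin{proof}
\emph{Step 1: We prove that $\cK$ is a $G$-invariant vector space, and that}
\begin{equation}\label{eq:difference}
g_\omega=g_{\omega'}\quad\Longrightarrow\quad P_\omega-P_{\omega'}\in\cK.
\end{equation}
By \eqref{eq:cocycle}, $\omega\mapsto P_\omega$ is additive on loops, so $\cK$ is a closed convex cone. Let $g\in G$, and let $\sigma,\sigma'$ be words with $g_\sigma=g$ and $g_{\sigma'}=g^{-1}$. If $\omega$ is a loop, so is $\sigma'\omega^n\sigma$, and
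$$\tfrac1nP_{\sigma'\omega^n\sigma}=P_\omega\circ g+\tfrac1nP_{\sigma'\sigma}\underset{n\to\infty}{\longrightarrow}P_\omega\circ g.$$
Thus $\cK$ is $G$-invariant. The element $-\mathrm{Id}\in G$ changes the sign of every cubic symbol, so $\cK$ is a vector space. Finally, if $g_\omega=g_{\omega'}=g$, then $P_\omega-P_{\omega'}=P_{\sigma'\omega}-P_{\sigma'\omega'}\in\cK$.

\medskip
\noindent\emph{Step 2: We prove that $1_ay^\alpha\in\cK$.}
For $b\in A$ and $|\beta|=3$, let $\cP_{b,\beta}$ be the space of symbols supported on the copy $b$ and homogeneous of degree $\beta_j$ in $(y_j,p_j)$ for each $j$. It is the tensor product of the symmetric powers of order $\beta_j$ of the standard representations of the factors $(b,j)$. Hence
$$\cP=\bigoplus_{b,\beta}\cP_{b,\beta}$$
is a decomposition into irreducible, pairwise non-isomorphic representations of $G$. By Step 1, $\cK$ is the sum of some of them. Suppose that $1_ay^\alpha\notin\cK$. Then the equivariant projection $\pi$ onto $\cP_{a,\alpha}$ vanishes on $\cK$.

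Let $\omega_*$ be a word with $g_{\omega_*}=-\mathrm{Id}$, and set $R=P_{\omega_*}/2$. For any letter $\omega=(s,\tau)$, we have $g_{\omega_*\omega}=g_{\omega\omega_*}$. By \eqref{eq:difference} and \eqref{eq:cocycle}, $\cK$ contains
$$\tfrac12\big(P_{\omega_*\omega}-P_{\omega\omega_*}\big)=P_\omega+R\circ g_\omega-R=(sC+R)\circ g_\omega-(sC+R).$$
We apply $\pi$ and differentiate at $\tau=0$. This gives $\{h_s,\,s\,\pi C+\pi R\}=0$ for all $s\in\R$. The coefficients of $s^0$ and $s^2$ in this identity yield
\begin{equation}\label{eq:coeff}
p\cdot\nabla_y(\pi R)=0,\qquad 2\nabla Q_a\cdot\nabla_y(\pi C)=\nabla_y|\nabla Q_a|^2\cdot\nabla_p(\pi R).
\end{equation}
Let $X(y)=\nabla_p(\pi R)(y,0)$. The terms of degree $2$ in $p$ of the first equation give $\partial_jX_k+\partial_kX_j=0$ for all $j,k$. So $X$ is a Killing field of $\R^d$, and in particular is affine. Since $X$ is homogeneous of degree $2$, it vanishes.

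At $p=0$, the second equation of \eqref{eq:coeff} now reads $\nabla Q_a\cdot\nabla_y(\pi C)=0$. But $\pi C$ is a nonzero multiple of $y^\alpha$, and
$$\nabla Q_a\cdot\nabla y^\alpha=\Big(\sum_j\mu_{a,j}\alpha_j\Big)y^\alpha\neq0.$$
This is a contradiction.

\medskip
\noindent\emph{Step 3: We iterate a loop.}
Let $P=t1_ay^\alpha\in\cK$, $\phi_1,\dots,\phi_N\in\mathcal S_A$ and $\eta>0$. The set
$$\mathcal B=\{e^{-i\theta P}\phi_\nu\,;\ \theta\in[0,1],\ 1\leq\nu\leq N\}$$
is bounded in $\mathcal S_A$. By definition of $\cK$, there exist a loop $\omega$ and $n\in\N^*$ such that $\|(P_\omega^w/n-P)f\|\leq\eta$ for all $f\in\mathcal B$. Replacing $(\omega,n)$ with $(\omega\omega,2n)$, we may assume that $U_\omega=\mathrm{Id}$. By \eqref{eq:order1}, uniformly for $f\in\mathcal B$,
$$\|\cU_\omega^\lambda J_\lambda f-J_\lambda e^{-in\lambda P}f\|\leq n\lambda\eta+o(\lambda).$$
Let $K=\lfloor1/(n\lambda)\rfloor$. Summing these estimates over $f=e^{-iln\lambda P}\phi_\nu$, $0\leq l<K$, and using $Kn\lambda\to1$, we obtain
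$$\|(\cU_\omega^\lambda)^KJ_\lambda\phi_\nu-J_\lambda e^{-iP}\phi_\nu\|\leq\eta+o(1).$$
Since $(\cU_\omega^\lambda)^K\in\cR_{\lambda|\omega|/n}$ and $\eta$ is arbitrary, $e^{-iP}\in\cG_A$.
\end{proof}

\subsection{Saturation}

\begin{proof}[Proof of Proposition \ref{prop:M}]
We know that $e^{i\Delta/2}\in\cG_A$. Fix $a\in A$, and let $\mathcal V$ be the vector space of continuous functions $f:\R^d\to\R$ such that $e^{it1_af}\in\cG_A$ for all $t\in\R$. We have to show that it contains every continuous function. Set $\mathcal E=\{\beta\in\N^d\,;\,y^\beta\in\mathcal V\}$, and let $\mathcal C$ be the set of exponents appearing in $C_a$. By Lemmas \ref{lem:quadratic} and \ref{lem:cubic}, $\mathcal E$ contains $2e_1,\dots,2e_d$ and $\mathcal C$.

\medskip
\noindent\emph{Step 1: We prove that}
\begin{equation}\label{eq:rule}
\alpha,\beta\in\mathcal E,\quad\alpha_j\beta_j\neq0\qquad\Longrightarrow\qquad\alpha+\beta-2e_j\in\mathcal E.
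\end{equation}
We use the limit of \cite{DN}, which is now available with both signs and in each variable separately. Let $f\in\mathcal V$ be a polynomial and $t\in\R$. By Lemma \ref{lem:quadratic}, $\cG_A$ contains the operator that acts on $\cH_a$ as
$$e^{-inf}e^{itn^{-2}\partial_j^2}e^{inf}=\exp\big(-it(-in^{-1}\partial_j+\partial_jf)^2\big),$$
and as the identity on the other components. Letting $n\to\infty$ and using \eqref{eq:core} on $C_c^\infty(\R^d)$, we find that $(\partial_jf)^2\in\mathcal V$. Polarization gives \eqref{eq:rule}.

\medskip
\noindent\emph{Step 2: We prove that $y^\beta\mathfrak A\subset\mathcal V$ for some $\beta$, where $\mathfrak A$ is the unital algebra generated by the $y_j^2$ and the $y^\alpha$, $\alpha\in\mathcal C$.}
Let $\alpha=e_j+e_k+e_l\in\mathcal C$, where the indices may coincide, and let $\beta\in\mathcal E$ with $\beta_j\geq1$. Applying \eqref{eq:rule} with the index $j$ gives $\beta-e_j+e_k+e_l\in\mathcal E$. Applying it again with the index $k$ gives
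\begin{equation}\label{eq:add}
\beta+2e_l\in\mathcal E.
\end{equation}
If the support of $\beta\in\mathcal E$ is a nonempty proper subset of $\{1,\dots,d\}$, then (H4) provides such an $\alpha$ with $j$ in the support and $l$ outside it. Starting from $2e_1$, we thus reach an element of $\mathcal E$ with full support.

Let $\beta\in\mathcal E$ have full support. By (H3), every index $l$ occurs in some element of $\mathcal C$, so \eqref{eq:add} holds for every $l$. For $\alpha\in\mathcal C$ with $\alpha_j\geq1$, \eqref{eq:rule} then gives $\beta+\alpha=(\beta+2e_j)+\alpha-2e_j\in\mathcal E$. The exponents $\beta+2e_l$ and $\beta+\alpha$ have full support, and Step 2 follows by induction.

\medskip
\noindent\emph{Step 3: Conclusion.}
Two points of $(\R^*)^d$ that are not separated by $\mathfrak A$ differ by a change of signs preserving $C_a$. They are therefore equal, by (H3). By the Stone--Weierstrass theorem, every continuous $f:\R^d\to\R$ is a locally uniform limit on $(\R^*)^d$ of a sequence in $y^\beta\mathfrak A$. By dominated convergence, the corresponding phase operators converge strongly, so $f\in\mathcal V$.
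\end{proof}

\section{Compression into the wells}\label{sec:compression}

In this section, $\Omega_a$ is the basin of the well $a$, and we prove the following result.

\begin{proposition}\label{prop:C}
Property {\rm(C)} holds, provided $r$ is small enough.
\end{proposition}

\subsection{Gradient descent}

\begin{lemma}\label{lem:descent}
Let $\psi_\nu\in C_c^\infty(\Omega_{a_\nu})$, $1\leq\nu\leq N$, and let $\rho,\eps>0$. There exist $U\in\cR_\eps$ and $\xi_\nu\in C_c^\infty(B(a_\nu,\rho))$ such that $\|\xi_\nu\|=\|\psi_\nu\|$ and $\|U\psi_\nu-\xi_\nu\|\leq\eps$ for all $\nu$.
\end{lemma}

\begin{proof}
A well attracts compact subsets of its basin uniformly. So there is $t_*>0$ such that the flow of $-\nabla W$ at time $t_*$ maps $\operatorname{supp}\psi_\nu$ into $B(a_\nu,\rho/2)$ for all $\nu$. Let $\Omega$ be a relatively compact open set containing these trajectories for $0\leq t\leq t_*$.

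Let $\theta=t_*/n$ and $\Psi(x)=\exp_x(-\theta\nabla W(x))$. By convergence of the Euler scheme, for $n$ large the sets $\Psi^l(\operatorname{supp}\psi_\nu)$, $0\leq l\leq n$, lie in $\Omega$, and the last one lies in $B(a_\nu,\rho)$. For $n$ large, $S=-\theta W/2$ also satisfies the assumption of Lemma \ref{lem:transport}, because the maps $\Phi_t$ are $C^1$-close to the identity on a compact neighbourhood of $\overline\Omega$. We fix such an $n$, and note that $\Phi_1=\Psi$.

By Lemma \ref{lem:transport}, given finitely many $f_\nu\in L^2(\Omega)$, for $\tau$ small the operator $e^{-i\tau H_0}e^{-i\theta W/(2\tau)}\in\cR_\tau$ maps each $f_\nu$ as close as we wish to a function of modulus $|\Psi_*f_\nu|$. We use this $n$ times, choosing each $\tau$ after the previous ones. We end with functions of norm $\|\psi_\nu\|$ supported in $B(a_\nu,\rho)$, which we approximate by smooth ones.
\end{proof}

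\subsection{A virial inequality}

On $B_a$, set $w=W-W(a)$. For $u>0$ and $\xi\in H^1_0(B_a)$, the potential and total energies are
$$\Pi_u(\xi)=u\int_{B_a}w|\xi|^2,\qquad E_u(\xi)=\|\nabla\xi\|^2+\Pi_u(\xi).$$
For $r$ small, $w$ is comparable to $|x|^2$ on $B_a$. The auxiliary Dirichlet problem
\begin{equation}\label{eq:dirichlet}
i\partial_t\xi=(-\Delta+uW)\xi\ \text{ in }B_a,\qquad\xi=0\ \text{ on }\partial B_a,
\end{equation}
preserves $H^2\cap H^1_0(B_a)$, the $L^2$-norm and $E_u$. For a harmonic oscillator, the time average of the potential energy is half the total energy. We need an approximate version of this fact.

\begin{lemma}\label{lem:virial}
If $r$ is small enough, there exists $\ell>0$ such that, for all $a\in A$ and $u>0$, every $H^1_0$ solution of \eqref{eq:dirichlet} satisfies
$$\frac{\sqrt u}{\ell}\int_0^{\ell/\sqrt u}\Pi_u(\xi(t))\,dt\leq\frac{11}{20}E_u(\xi).$$
\end{lemma}

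\begin{proof}
By density, we may assume that $\xi(0)$ is a finite sum of eigenfunctions, which are $C^2$ up to the boundary. Let $f=|x|^2/2$ and $I(t)=\operatorname{Im}\int\overline\xi\,\nabla f\cdot\nabla\xi$. The virial identity, proved in Appendix \ref{app}, reads
\begin{equation}\label{eq:virial}
I'=2\int\Hess f(\nabla\xi,\nabla\overline\xi)-\frac12\int(\Delta^2f)|\xi|^2-u\int(\nabla f\cdot\nabla W)|\xi|^2-r\int_{\partial B_a}|\partial_n\xi|^2.
\end{equation}
As $r\to0$, we have on $B_a$ that $\Hess f\leq(1+o(1))\mathrm{Id}$ and $\nabla f\cdot\nabla W\geq(2-o(1))w$, while $\Delta^2f$ stays bounded. Moreover $\|\xi\|\leq cr\|\nabla\xi\|$ by Poincar\'e's inequality. With $\delta=1/20$ and $r$ small, we obtain
$$I'\leq2(1+\delta)\|\nabla\xi\|^2-2(1-\delta)\Pi_u=2(1+\delta)E_u-4\Pi_u.$$
On the other hand, $|I|\leq\||x|\xi\|\,\|\nabla\xi\|\leq c_0E_u/\sqrt u$, with $c_0$ independent of $u$ and $\xi$. Take $\ell=c_0/\delta$ and average over $[0,\ell/\sqrt u]$. The average of $4\Pi_u$ is then at most $(2+4\delta)E_u$.
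\end{proof}

\subsection{Reaching arbitrarily small scales}

\begin{proof}[Proof of Proposition \ref{prop:C}]
We fix $r$ as in Lemma \ref{lem:virial}. Let $\psi_\nu\in C_c^\infty(\Omega_{a_\nu})$, $1\leq\nu\leq N$, and $\eps>0$. The constants $c$ may depend on $r$, $N$ and the norms $\|\psi_\nu\|$, but not on the parameters $\rho$, $u_0$ and $n$ chosen below. For $\rho<r/2$, let $U$ and $\xi_\nu^0$ be given by Lemma \ref{lem:descent}. Note that $\chi\xi_\nu^0=\xi_\nu^0$.

\medskip
\noindent\emph{Step 1: We deepen the wells in the auxiliary problem.}
Let $u_0\geq1$ and $u_n=(11/10)^nu_0$. We construct $\xi_\nu^n\in H^2\cap H^1_0(B_{a_\nu})$ by induction, and set $\mathsf E_n=\sum_\nu E_{u_n}(\xi_\nu^n)$.

Let the $\xi_\nu^n$ evolve by \eqref{eq:dirichlet} with $u=u_n$. By Lemma \ref{lem:virial}, there is a time $\tau_n\leq\ell/\sqrt{u_n}$ at which the sum of their potential energies is at most $\frac{11}{20}\mathsf E_n$. Let $\xi_\nu^{n+1}$ be the states at that time. Replacing $u_n$ with $u_{n+1}$ increases the potential energy by one tenth, so
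$$\mathsf E_{n+1}\leq\Big(1+\frac{11}{200}\Big)\mathsf E_n\leq\Big(\frac{11}{10}\Big)^{3/5}\mathsf E_n.$$
Therefore
\begin{equation}\label{eq:energy}
\mathsf E_n\leq\mathsf E_0\,(u_n/u_0)^{3/5},\qquad\sum_{n\geq0}\tau_n\leq c/\sqrt{u_0}.
\end{equation}

\medskip
\noindent\emph{Step 2: We return to the true equation.}
If $\xi$ is an $H^2\cap H^1_0$ solution of \eqref{eq:dirichlet}, then
$$\|(i\partial_t-H_u)(\chi\xi)\|=\|[\Delta,\chi]\xi-V\chi\xi\|\leq c\|\nabla\xi\|.$$
Let $Y_n=e^{-i\tau_{n-1}H_{u_{n-1}}}\cdots e^{-i\tau_0H_{u_0}}$. By \eqref{eq:duhamel} and \eqref{eq:energy}, for every $n$,
$$\|Y_n\xi_\nu^0-\chi\xi_\nu^n\|\leq c\sum_{l\geq0}\Big(\frac{\mathsf E_l}{u_l}\Big)^{1/2}\leq c\Big(\frac{\mathsf E_0}{u_0}\Big)^{1/2}\leq c\Big(\rho^2+\frac1{u_0}\sum_{\nu'}\|\nabla\xi_{\nu'}^0\|^2\Big)^{1/2}.$$
We first fix $\rho$ small, which determines the $\xi_\nu^0$, and then $u_0$ large. In this way,
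\begin{equation}\label{eq:stage2}
Y_n\in\cR_\eps\quad\text{and}\quad\|Y_n\xi_\nu^0-\chi\xi_\nu^n\|\leq\eps\qquad\text{for all }n\text{ and }\nu.
\end{equation}

\medskip
\noindent\emph{Step 3: We truncate the profiles.}
Let $\lambda=u_n^{-1/4}$. Define $f_\nu\in\cH_{a_\nu}$ by $f_\nu(y)=\lambda^{d/2}(m^{1/2}\xi_\nu^n)(\lambda y)$, extended by $0$. Then $J_\lambda f_\nu=\chi\xi_\nu^n$ and $\|f_\nu\|=\|\psi_\nu\|$. By \eqref{eq:energy},
$$\|\nabla f_\nu\|^2+\||y|f_\nu\|^2\leq c\lambda^2\mathsf E_n\leq c'\lambda^{-2/5},$$
where $c'$ does not depend on $n$. Let $\phi_\nu$ be the projection of $f_\nu$ onto the spectral subspace where $-\Delta+|y|^2\leq\lambda^{-1/2}$. It is a finite sum of Hermite functions, and
\begin{equation}\label{eq:truncation}
\|f_\nu-\phi_\nu\|^2\leq c'\lambda^{1/10},\qquad\|\phi_\nu\|_{(3)}\leq c\|(-\Delta+|y|^2)^{3/2}\phi_\nu\|\leq c\lambda^{-3/4}.
\end{equation}

\medskip
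\noindent\emph{Step 4: We shrink the scale without changing the profiles.}
Lemma \ref{lem:quadratic}, applied to $h=-(\log2)\,y\cdot p$, provides a word $\omega$ such that $U_\omega\phi=2^{d/2}\phi(2\,\cdot)$. Then $J_{\lambda'}U_\omega=J_{\lambda'/2}$ for every $\lambda'$. For $l\geq1$, set
$$D_l=\cU_\omega^{\lambda/2^{l-1}}\cdots\,\cU_\omega^{\lambda/2}\,\cU_\omega^{\lambda}\ \in\cR_{2\lambda^2|\omega|}.$$
Summing \eqref{eq:order0} over the scales $\lambda,\lambda/2,\dots$ and using \eqref{eq:truncation}, we obtain, for every $l$,
\begin{equation}\label{eq:stage3}
\|D_lJ_\lambda\phi_\nu-J_{\lambda/2^l}\phi_\nu\|\leq c\lambda\|\phi_\nu\|_{(3)}\leq c\lambda^{1/4}.
\end{equation}
We now fix $n$ large, which fixes $\lambda$ and the profiles $\phi_\nu$. By \eqref{eq:stage2}, \eqref{eq:truncation} and \eqref{eq:stage3},
$$D_lY_nU\in\cR_{3\eps}\quad\text{and}\quad\|D_lY_nU\psi_\nu-J_{\lambda/2^l}\phi_\nu\|\leq3\eps\qquad\text{for all }l\text{ and }\nu.$$
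This is (C), with the sequence of scales $(\lambda/2^l)_{l\geq1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
The wells are isolated, so there are at most countably many. Their basins are disjoint, and they cover $M$ up to a null set by (H1). By Propositions \ref{prop:M}, \ref{prop:C} and \ref{prop:strategy}, $\cR_0$ contains every unitary that maps each $L^2(\Omega_a)$ onto itself. In particular, it contains all phases. Proposition \ref{prop:phases} then gives $\cR_0=\UU$.
\end{proof}

\section{Generic smooth potentials}\label{sec:generic}

\begin{proof}[Proof of Theorem \ref{thm:generic}, Statement 2]
Let $X=C^k(M,\R)$ if $M$ is compact, and $X=C_b^k(\R^d,\R)$ if $M=\R^d$. Let $O_V$ be a dense open set on which $V$ is locally bounded. We set
$$\delta_W=|\nabla W|+|\det\Hess W|,\qquad\mathcal M=\{W\in X\,;\ \textstyle\inf_M\delta_W>0\}.$$
The set $\mathcal M$ is open in $X$.

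\medskip
\noindent\emph{Step 1: We prove that $\mathcal M$ is dense.}
For compact $M$, this is the density of Morse functions. Let $M=\R^d$, $W\in X$, $\eta>0$ and $K=[0,1]^d$. By Sard's theorem, for each $f\in C^2(K)$ there is $v\in\R^d$ with $|v|<\eta$ and $\min_K\delta_{f+v\cdot x}>0$. The same $v$ gives a uniform positive lower bound on a $C^2$-neighbourhood of $f$. The functions $W(n+\cdot)$, $n\in\Z^d$, form a relatively compact subset of $C^2(K)$. Hence there exist $c>0$ and vectors $v_n$ with $|v_n|<\eta$ such that $\delta_{W+v_n\cdot x}\geq c$ on $n+K$, for all $n$.

Fix $\zeta\in C_c^\infty((-\frac12,\frac32)^d)$, equal to $1$ near $K$. Add to $W$ the sum of the functions $\zeta(x-n)\,v_n\cdot(x-n)$, for $n$ in one class modulo $2\Z^d$. Their supports are disjoint, so this perturbation tends to $0$ in $X$ with $\eta$. It makes $\delta_W$ uniformly positive on the cubes $n+K$ of that class. We treat the $2^d$ classes in turn, each time with $\eta$ small enough to keep the previous lower bounds positive.

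\medskip
\noindent\emph{Step 2: We prove that every $W\in\mathcal M$ satisfies {\rm(H1)}.}
Along a trajectory of $-\nabla W$, the function $t\mapsto|\nabla W(x(t))|^2$ is integrable on $(0,\infty)$ and Lipschitz, so it tends to $0$. For $t$ large, $\Hess W(x(t))$ therefore has a uniformly bounded inverse. Since the third derivatives of $W$ are bounded, the inverse function theorem provides a critical point at distance $O(|\nabla W(x(t))|)$ from $x(t)$. It also shows that the critical points are uniformly separated. Thus $x(t)$ converges to one of them.

There are at most countably many critical points, and all are nondegenerate. By the stable manifold theorem, the points attracted by a critical point that is not a well form a null set. This proves (H1).

\medskip
\noindent\emph{Step 3: Conclusion.}
For a compact set $K\subset M$, let $\mathcal M_K$ be the set of $W\in\mathcal M$ whose wells $a$ in $K$ satisfy three conditions: they lie in $O_V$, the numbers $\mu_{a,j}$ are pairwise distinct, and no coefficient of any $C_a$ vanishes.

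Only finitely many critical points lie in $K$. They depend continuously on $W\in X$, and so do the derivatives of $W$ of order at most $3$ at these points, as well as the eigendirections associated with simple eigenvalues. Hence $\mathcal M_K$ is open.

It is also dense in $\mathcal M$. Indeed, near each well in $K$ we add successively three small polynomials, multiplied by a cutoff function. A linear one moves the well into $O_V$. A quadratic one, centred at the new well, separates the eigenvalues. A cubic one makes all the coefficients of $C_a$ nonzero. Small enough perturbations create no other critical point.

If $M$ is compact, Theorem \ref{thm:explicit} applies to every element of the open dense set $\mathcal M_M$. If $M=\R^d$, it applies to every element of the residual set $\bigcap_{n\geq1}\mathcal M_{[-n,n]^d}$.
\end{proof}

\appendix
\section{Appendix}\label{app}

\begin{proof}[Proof of formula \eqref{eq:virial}]
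Let $X=\nabla f$, seen as a derivation. Since $\xi$ vanishes on $\partial B_a$, an integration by parts and \eqref{eq:dirichlet} give
$$I'=\operatorname{Im}\int\partial_t\overline\xi\,\big(2X\xi+(\Delta f)\xi\big)=\operatorname{Re}\int\big(-\Delta\overline\xi+uW\overline\xi\big)\big(2X\xi+(\Delta f)\xi\big).$$
The terms containing $W$ add up to
$$u\int W\operatorname{div}(|\xi|^2X)=-u\int(\nabla f\cdot\nabla W)|\xi|^2.$$
On $\partial B_a$, we have $X=r\partial_n$ and $|\nabla\xi|=|\partial_n\xi|$. By Green's formula, the other terms add up to
$$\int\Big(2\Hess f(\nabla\xi,\nabla\overline\xi)+\operatorname{div}(|\nabla\xi|^2X)+\frac12\nabla\Delta f\cdot\nabla|\xi|^2\Big)-2r\int_{\partial B_a}|\partial_n\xi|^2.$$
The divergence term contributes $r\int_{\partial B_a}|\partial_n\xi|^2$, and the next one contributes $-\frac12\int(\Delta^2f)|\xi|^2$. This gives \eqref{eq:virial}.
\end{proof}

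\begin{thebibliography}{99}

\bibitem{AKP} A. Agrachev, B. Kazandjian and E. Pozzoli, \emph{Good Lie brackets for classical and quantum harmonic oscillators}, 2025.

\bibitem{AS} A. Agrachev and Yu. Sachkov, \emph{Control Theory from the Geometric Viewpoint}, Springer, 2004.

\bibitem{BMS} J. M. Ball, J. E. Marsden and M. Slemrod, \emph{Controllability for distributed bilinear systems}, SIAM J. Control Optim. 20 (1982).

\bibitem{BCP} K. Beauchard, R. Carles and E. Pozzoli, \emph{Small-time approximate controllability of the logarithmic Schr\"odinger equation}, ESAIM Control Optim. Calc. Var. (2026).

\bibitem{BCT} K. Beauchard, J.-M. Coron and H. Teismann, \emph{Minimal time for the bilinear control of Schr\"odinger equations}, Systems Control Lett. 71 (2014).

\bibitem{BP24} K. Beauchard and E. Pozzoli, \emph{Examples of small-time controllable Schr\"odinger equations}, arXiv:2407.05698.

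\bibitem{BP25} K. Beauchard and E. Pozzoli, \emph{Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms}, arXiv:2410.02383.

\bibitem{BBS} I. Beschastnyi, U. Boscain and M. Sigalotti, \emph{An obstruction to small-time controllability of the bilinear Schr\"odinger equation}, arXiv:1911.12994.

\bibitem{BCCS} U. Boscain, M. Caponigro, T. Chambrion and M. Sigalotti, \emph{A weak spectral condition for the controllability of the bilinear Schr\"odinger equation with application to the control of a rotating planar molecule}, Comm. Math. Phys. 311 (2012).

\bibitem{BDP} R. Buffe, A. Duca and H. Parada, \emph{Saturating spaces for the squared-gradient nonlinearity on compact Riemannian manifolds via Nash embeddings}, arXiv:2610.29952.

\bibitem{DN} A. Duca and V. Nersesyan, \emph{Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 27 (2025).

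\bibitem{Fol} G. B. Folland, \emph{Harmonic Analysis in Phase Space}, Princeton University Press, 1989.

\bibitem{GPRR} P. T. Grochowski, H. Pichler, C. A. Regal and O. Romero-Isart, \emph{Quantum control of continuous systems via nonharmonic potential modulation}, arXiv:2311.16819.

\bibitem{JS} V. Jurdjevic and H. J. Sussmann, \emph{Control systems on Lie groups}, J. Differential Equations 12 (1972).

\bibitem{Kau} R. Kaufman, \emph{A functional method for linear sets}, Israel J. Math. 5 (1967).

\bibitem{LHLW} J. Leng, E. Hickman, J. Li and X. Wu, \emph{Quantum Hamiltonian descent}, arXiv:2303.01471.

\bibitem{LB} S. Lloyd and S. L. Braunstein, \emph{Quantum computation over continuous variables}, Phys. Rev. Lett. 82 (1999).

\bibitem{MS} P. Mason and M. Sigalotti, \emph{Generic controllability properties for the bilinear Schr\"odinger equation}, Comm. Partial Differential Equations 35 (2010).

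\bibitem{Ner10} V. Nersesyan, \emph{Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010).

\bibitem{Ner26} V. Nersesyan, \emph{Approximate controllability in Sobolev spaces of periodic nonlinear Schr\"odinger equations with bilinear controls}, arXiv:2611.29569.

\bibitem{Par} H. Parada, \emph{Small-time approximate controllability of bilinear Schr\"odinger equations on compact normal homogeneous spaces}, arXiv:2610.29940.

\bibitem{Poz} E. Pozzoli, \emph{Approximate controllability in small times of bilinear Schr\"odinger equations with magnetic drift}, arXiv:2605.23665.

\bibitem{RS1} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, 1972.

\bibitem{RS2} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics II: Fourier Analysis, Self-Adjointness}, Academic Press, 1975.

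\end{thebibliography}

\end{document}
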